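\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tw}{\mathbin{\widetilde\times}}

\begin{document}

\title[The Recognition Problem for $S^2\times S^2$]{Small Euler Characteristics and the Recognition Problem for $S^2\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a triangulated closed $4$--manifold is homeomorphic, or PL homeomorphic, to $S^2\times S^2$. Markov's problem for $\#_k(S^2\times S^2)$ is thus settled for every $k\geq 1$; the best previous result required $k\geq 7$. We also show that triviality is undecidable for group presentations with only two more relators than generators. The method is to attach the relations of a group to distinct characters of a finite cyclic subgroup, so that a single relator implies all of them.
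\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a fixed closed $4$--manifold. Can an algorithm decide whether a given triangulated $4$--manifold is homeomorphic to $X$? Markov \cite{Markov} showed that the answer is no for a connected sum $\#_k(S^2\times S^2)$ with $k$ large, and it has been a problem ever since to determine for which $k$ this holds. In dimensions at least five even the sphere cannot be recognized, by a theorem of S.~P.~Novikov (see \cite{CL}).

\begin{definition}
A closed triangulated $4$--manifold $X$ is \emph{unrecognizable} if, for each of the three relations of PL homeomorphism, homeomorphism and homotopy equivalence, no algorithm decides whether a given closed triangulated $4$--manifold stands in that relation to $X$.
\end{definition}

The PL and smooth classifications agree in dimension four, and we pass freely between them. Throughout the paper $\Pi$ is a fixed finitely presented group on two generators with unsolvable word problem \cite[Chapter IV]{LS}, and $w$ is a word in these generators. Here is the main result.

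\begin{thma}
Let $X$ be $S^2\times S^2$ or the twisted bundle $S^2\tw S^2$. There is an algorithm which assigns to each $w$ a closed triangulated $4$--manifold $M_w$ such that
\begin{enumerate}
\item $M_w$ is PL homeomorphic to $X$ if $w=1$ in $\Pi$, and
\item $M_w$ is not simply connected if $w\neq 1$ in $\Pi$.
\end{enumerate}
In particular $X$ is unrecognizable.
\end{thma}

It follows that every closed $4$--manifold with an $S^2\times S^2$ summand is unrecognizable (Corollary \ref{cor:sum}). The case $k=0$ of Markov's problem, the $4$--sphere, is not settled here.

The difficulty in dimension four is the Euler characteristic. Markov starts from a family of presentations for which triviality is undecidable (Adian \cite{Adian}, Rabin \cite{Rabin}). A presentation with $d$ generators and $r$ relators has a $5$--dimensional thickening, whose boundary has Euler characteristic $2(1+r-d)$. If the thickening is spin and the group is trivial, this boundary is homeomorphic to $\#_{r-d}(S^2\times S^2)$. Progress has therefore come from economical presentations of groups with unsolvable word problem. For homeomorphism, Shtan'ko \cite{Shtanko} obtained $k=14$, Gordon \cite{Gordon} $k=12$, and Tancer \cite{Tancer} $k=9$. Recently Kegel, Li and Ren \cite{KLR} found a family with $r-d=7$, which gives $k=7$. We improve this as follows.

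\begin{thmb}
There are an integer $d$ and an algorithm which assigns to each $w$ a presentation with $d$ generators and $d+2$ relators, whose group is trivial if and only if $w=1$ in $\Pi$.
\end{thmb}

Our approach comes from the study of minimal Euler characteristics by Adem and Hambleton \cite{AH}. For a finite group $G$ they construct a $4$--manifold with fundamental group $G$ and Euler characteristic $2\mu_2(G)$. Swan's invariant $\mu_2(G)$ \cite{Swan} is a \emph{maximum} over irreducible coefficient modules, and not a sum, so relations which belong to different modules can share a $2$--cell. In \cite[Example 5.9]{AH} the $\binom k2$ commutator relations of $(\bZ/2)^k$, $k>2$, belong to distinct characters of a cyclic group of order $2^k-1$, and the semidirect product has $\mu_2=1$ however large $k$ may be.

The passage from modules to manifolds in \cite{AH} uses topological surgery, which is not available for our groups. Instead we make the sharing of a $2$--cell exact at the level of presentations (Theorem \ref{thm:compress}). This works for a special class of iterated amalgams, which we call \emph{towers}. We then show that towers are flexible enough to have unsolvable word problem (Theorem \ref{thm:tower}). The height of the tower has no effect on the Euler characteristic, so we need no economical presentation of $\Pi$.

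Theorem B and Markov's construction would give $k=2$. We save one more summand by replacing part of the thickening with the exterior of a twist-spun knot. The same construction has the following consequence.

\begin{thmc}
There is a smoothly embedded $2$--sphere in $S^2\times S^2$ whose complement has a fundamental group with unsolvable word problem.
\end{thmc}

Several ingredients are borrowed. Merging relators with the help of elements of coprime orders goes back at least to Hog, Lustig and Metzler \cite{HLM}, and it is an important tool for short presentations of finite simple groups \cite{GKKL}. Section \ref{sec:word} uses Mihailova's fibre products \cite{Mihailova} and a variant of Higman's method for forming joins of benign subgroups \cite{Higman}. The amalgamation along a free subgroup in Section \ref{sec:B} is the usual device in proofs of the Adian--Rabin theorem.

The plan of the paper is the following. Towers are introduced in Section \ref{sec:one}, and their word problem is studied in Section \ref{sec:word}. Theorem B is proved in Section \ref{sec:B}, and Theorems A and C in Section \ref{sec:surgery}. Section \ref{sec:remarks} contains remarks and questions about the remaining cases.

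\section{Many relations in one relator}\label{sec:one}

We write $x^g=g^{-1}xg$ and $[x,y]=x^{-1}y^{-1}xy$, and groups act on the right. Fix primes $3=p_1<p_2<\cdots$ with $p_{k+1}>2^{p_k}$, and put $q_k=2^{p_k}-1$.

\begin{lemma}\label{lem:primes}
Each $q_k$ is prime to every $p_j$. Multiplication by $2$ generates a group of order $p_k$ which acts freely on the non-zero elements of $\bZ/q_k$.
\end{lemma}

\begin{proof}
If a prime $r$ divides $q_k$, then $2$ has order $p_k$ modulo $r$. Hence $p_k<r<p_{k+1}$, which proves the first statement. It also shows that $2^c-1$ is prime to $q_k$ for $0<c<p_k$, which proves the second.
\end{proof}

Let $Q_k$ be the metacyclic group of order $p_kq_k$ given by
\[
Q_k=\la\, a_k,\ell_k \mid a_k^{p_k}=\ell_k^{q_k}=1,\ \ \ell_k^{a_k}=\ell_k^2\,\ra .
\]

\begin{definition}
A \emph{tower} of height $n$ is a sequence of groups $1=G_0,G_1,\dots,G_n$ obtained as follows. At stage $k$ choose a subset $S_k\subseteq\{1,\dots,k-1\}$ and a word $z_k$ in the letters $a_j,\ell_j$ with $j<k$, and put
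\[
H_k=\la\, z_k,\ a_j\ (j\in S_k)\,\ra\leq G_{k-1}.
\]
Then $G_k$ is the quotient of $G_{k-1}*Q_k$ by the relations that $a_k$ centralizes $G_{k-1}$ and $\ell_k$ centralizes $H_k$.
\end{definition}

Equivalently,
\begin{equation}\label{eq:amalgam}
G_k=\bigl(G_{k-1}\times\la a_k\ra\bigr)*_{H_k\times\la a_k\ra}\bigl(H_k\times Q_k\bigr).
\end{equation}
In particular $G_{k-1}$ and $Q_k$ embed in $G_k$. The elements $a_1,\dots,a_n$ commute, so $a=a_1\cdots a_n$ has odd order $m=p_1\cdots p_n$. We have $a_j=a^{\epsilon_j}$, where $\epsilon_j\equiv 1 \pmod{p_j}$ and $\epsilon_j\equiv 0\pmod{m/p_j}$.

\begin{theorem}\label{thm:compress}
For every tower of height $n$ there are powers $g_1,\dots,g_n$ of the letter $a$, and a word $U$ in $a,x_1,\dots,x_n$, such that $G_n$ is a retract of
\begin{equation}\label{eq:Gamma}
\Gamma=\la\, a,x_1,\dots,x_n \mid a^m=1,\ \ x_k^{g_k}=x_k^2\ (1\leq k\leq n),\ \ U=1\,\ra .
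\end{equation}
The inclusion $G_n\to\Gamma$ sends $a$ to $a$.
\end{theorem}

\begin{proof}
In $\Gamma$ we use $a_j$ as an abbreviation for $a^{\epsilon_j}$. Put
\[
T_k=S_k\cup\{k,\dots,n\},\qquad g_k=\prod_{j\in T_k}a_j,\qquad m_k=\prod_{j\in T_k}p_j .
\]
We first draw consequences from the relations other than $U=1$. Since $g_k^{m_k}=1$, the order of $x_k$ divides $2^{m_k}-1$. Put $e_k=(2^{m_k}-1)/q_k$, and use $\ell_k$ as an abbreviation for $x_k^{e_k}$. Then $\ell_k^{q_k}=1$ and $\ell_k^{g_k}=\ell_k^2$. Hence $\ell_k$ commutes with $g_k^{p_k}$, and the powers of this element include every $a_j$ with $j\in T_k\setminus\{k\}$. Therefore
\begin{equation}\label{eq:eigen}
\ell_k^{q_k}=1,\qquad \ell_k^{a_k}=\ell_k^2,\qquad [\ell_k,a_j]=1\ \text{ if $j\in S_k$ or $j>k$}.
\end{equation}

Now define
\[
u_k=[z_k,\ell_k],\qquad U=u_nu_{n-1}\cdots u_1 .
\]
We show by downward induction that every $u_k$ is trivial in $\Gamma$. Suppose that $u_j=1$ for all $j>k$, so that $u_k=(u_{k-1}\cdots u_1)^{-1}$. The right side is a word in the $a_j$ and $\ell_j$ with $j<k$, so it commutes with $a_k$ by \eqref{eq:eigen}. For the same reason $z_k$ commutes with $a_k$. Put $y=\ell_k^{z_k}$. Then $u_k=y^{-1}\ell_k$ and $y^{a_k}=y^2$, whence
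\[
y^{-1}\ell_k=u_k=u_k^{a_k}=y^{-2}\ell_k^2 .
\]
Multiplying by $y$ on the left and by $\ell_k^{-1}$ on the right gives $1=y^{-1}\ell_k=u_k$, as required.

All the defining relations of $G_n$ have now been verified in $\Gamma$, so there is a homomorphism $G_n\to\Gamma$ respecting the names $a_k$ and $\ell_k$. To construct a left inverse, note that
\[
e_k=\sum_{0\leq i<m_k/p_k}2^{ip_k}\equiv m_k/p_k \pmod{q_k}.
\]
By Lemma \ref{lem:primes} there is an integer $f_k$ with $e_kf_k\equiv 1\pmod{q_k}$. Send $a$ to $a\in G_n$ and $x_k$ to $\ell_k^{f_k}\in G_n$. This takes $x_k^{e_k}$ to $\ell_k$. The relations \eqref{eq:Gamma} are satisfied, because $\ell_k^{g_k}=\ell_k^2$ and $[z_k,\ell_k]=1$ in $G_n$.
\end{proof}

\begin{remark}
The element $a_k$ acts by squaring on $\la\ell_k\ra$ and trivially on $\la \ell_j\ra$ for $j<k$. This is the analogue of the distinct characters in \cite[Example 5.9]{AH}. The calculation with $u_k^{a_k}$ takes the place of projection onto an eigenspace.
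\end{remark}

\section{Towers with unsolvable word problem}\label{sec:word}

The aim of this section is the following result.

\begin{theorem}\label{thm:tower}
There are a tower $G_n$ and an algorithm assigning to each $w$ a word $\omega_w$ in the generators of $G_n$, such that $\omega_w=1$ if $w=1$ in $\Pi$, and $\omega_w$ has infinite order otherwise.
\end{theorem}

Each subgroup $H_k$ is generated by one element together with some of the $a_j$. The next observation shows that it can nevertheless be large.

\begin{lemma}\label{lem:extract}
Let $a_1,\dots,a_r,\ell_1,\dots,\ell_r,y$ be elements of a group. Suppose that $\ell_i^{a_i}=\ell_i^2$, and that $a_i$ commutes with $y$ and with $\ell_j$ for $j>i$. Then the subgroup generated by the $a_i$ and $z=\ell_1\cdots\ell_r\,y$ contains $y$ and every $\ell_i$.
\end{lemma}

\begin{proof}
We have $z^{a_1}z^{-1}=\ell_1$. Now apply induction to $\ell_1^{-1}z$.
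\end{proof}

For the first four stages of the tower take $S_k=\{1,\dots,k-1\}$, with $z_1=z_2=1$ and $z_3=z_4=\ell_1\ell_2$. Then $H_2=\la a_1\ra$, and Lemma \ref{lem:extract} gives $H_3=G_2$ and $H_4=G_2\times\la a_3\ra$. Hence the group $E=G_4$ is a direct product $V\times V'$, where
\[
V=\bigl(\la\ell_1\ra*\la\ell_2\ra\bigr)\rtimes\la a_1,a_2\ra,\qquad
V'=\bigl(\la\ell_3\ra*\la\ell_4\ra\bigr)\rtimes\la a_3,a_4\ra .
\]
Put $A=\la a_1,a_2,a_3,a_4\ra$.

\begin{proposition}\label{prop:fibre}
There are elements $b_1,b_2\in E$ and a proper subgroup $L=\la A,h_1,\dots,h_s\ra$ of $E$, with $s\geq 2$, such that $w(b_1,b_2)\in L$ if and only if $w=1$ in $\Pi$.
\end{proposition}

\begin{proof}
The kernel of $\la\ell_1\ra*\la\ell_2\ra\to\la\ell_1\ra\times\la\ell_2\ra$ is free on the commutators $[\ell_1^i,\ell_2^j]$ with $0<i<q_1$ and $0<j<q_2$ \cite[\S I.1.3]{Serre}. By Lemma \ref{lem:primes} the group $\la a_1,a_2\ra$ permutes this basis freely. There are $(q_1-1)(q_2-1)/p_1p_2\geq 2$ orbits. Choose basis elements $b_1,b_2$ from different orbits. Then
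\[
V_0=\la a_1,a_2,b_1,b_2\ra\cong\la a_1,a_2\ra*F(b_1,b_2),
\]
where $F(b_1,b_2)$ is free of rank two. In the same way we find $V_0'=\la a_3,a_4\ra*F(b_1',b_2')$ in $V'$.

Let $\phi\colon V_0\to\Pi$ and $\phi'\colon V_0'\to\Pi$ kill the $a_j$ and send $b_i$, respectively $b_i'$, to the $i$-th generator of $\Pi$. Let $L$ be generated by $A$, the elements $b_1b_1'$ and $b_2b_2'$, and the elements $R(b_1,b_2)$, where $R$ runs over the relators of $\Pi$. Every element $vv'$ of $L$, with $v\in V_0$ and $v'\in V_0'$, satisfies $\phi(v)=\phi'(v')$, since the generators do. Thus $w(b_1,b_2)\in L$ implies $w=1$ in $\Pi$, and in particular $L\neq E$.

Conversely, $L$ projects onto $V_0$, so $L\cap V_0$ is normal in $V_0$. It contains every $R(b_1,b_2)$, and hence it contains $w(b_1,b_2)$ whenever $w=1$ in $\Pi$.
\end{proof}

We would like to adjoin an element whose centralizer in $E$ is $L$. This cannot be done in one stage, so we treat the $h_i$ one at a time. Permutation representations will show that the centralizer does not become too large.

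\begin{definition}
Let $k\geq4$. A \emph{marked $G_k$--set} is a $G_k$--set with two points $o$ and $o'$, such that $E$ fixes $o$ and the stabilizer of $o'$ in $E$ is $L$.
\end{definition}

Since $L\neq E$, the marked points are distinct. An example for $k=4$ is the disjoint union of a fixed point and the coset space $L\backslash E$.

\begin{lemma}\label{lem:marked}
Let $k>4$, and let $(\Omega,o,o')$ be a marked $G_{k-1}$--set.
\begin{enumerate}
\item If $H_k\leq L$, then there is a marked $G_k$--set which contains $\Omega$ as a $G_{k-1}$--subset, has the same marked points, and satisfies $o\,\ell_k=o'$.
\item If $H_k$ fixes $o$, and $g\in G_{k-1}$ satisfies $og=o'$, then there is a marked $G_k$--set in which $\ell_k^{\,g}$ carries the first marked point to the second.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Enlarge $\Omega$ to $\Omega^+$ by adding points $d_2,\dots,d_{q_k-1}$ fixed by $G_{k-1}$. Put $d_0=o$ and $d_1=o'$, and let $D$ be the set of all the $d_i$. On $\Omega^+\times\bZ/p_k$, let $G_{k-1}$ act through the first factor and let $a_k$ add $1$ to the second. We identify $\Omega$ with $\Omega\times\{0\}$.

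Identify $D\times\bZ/p_k$ with $Q_k$ by $(d_i,j)\mapsto\ell_k^ia_k^j$, so that $a_k$ acts on it by right multiplication. Let $\ell_k$ act on this subset by right multiplication, and trivially on its complement. The relations of $Q_k$ hold on both parts. The group $L$ fixes $D\times\bZ/p_k$ pointwise and preserves its complement, so $\ell_k$ commutes with $H_k$. This defines an action of $G_k$, and $(d_0,0)\ell_k=(d_1,0)$.

(2) Let $W$ be the free $\bZ/q_k$--module with basis $\{\delta_x : x\in\Omega\}$, on which $G_{k-1}$ acts by permuting the basis. Let $a_k$ act by $v\mapsto 2v$ and $\ell_k$ by $v\mapsto v+\delta_o$. The relations of $Q_k$ hold, and $a_k$ commutes with $G_{k-1}$. For $h\in G_{k-1}$ the conjugate $\ell_k^{\,h}$ is translation by $\delta_{oh}$, so $\ell_k$ commutes with $H_k$. Thus $G_k$ acts on $W$. The points $0$ and $\delta_{o'}$ make $W$ a marked set, and $\ell_k^{\,g}$ carries $0$ to $\delta_{o'}$.
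\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:tower}]
We extend the tower to height $n=2s+3$, taking $S_k=\{1,2,3,4\}$ for all $k>4$. For $1\leq i\leq s$ we construct an element $\sigma_i\in G_{2i+3}$ with the following properties:
\begin{enumerate}
\item[(a)] $\sigma_i$ commutes with $A$ and with $h_1,\dots,h_i$;
\item[(b)] there is a marked $G_{2i+3}$--set in which $o\,\sigma_i=o'$.
\end{enumerate}
For $i=1$ take $z_5=h_1$ and $\sigma_1=\ell_5$, and apply Lemma \ref{lem:marked}(1).

Let $i\geq 2$. Take $z_{2i+2}=h_i$, and write $\tau_i=\ell_{2i+2}$. This element commutes with $A$ and $h_i$. By (b) for $\sigma_{i-1}$ and Lemma \ref{lem:marked}(1), there is a marked $G_{2i+2}$--set $\Omega_i$ in which
\begin{equation}\label{eq:both}
o\,\sigma_{i-1}=o'=o\,\tau_i .
\end{equation}
Next take $z_{2i+3}=\ell_1\ell_2\ell_3\ell_4\,\sigma_{i-1}\tau_i^{-1}$, and write $\rho_i=\ell_{2i+3}$. Since $\sigma_{i-1}\tau_i^{-1}$ commutes with $A$, Lemma \ref{lem:extract} gives
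\[
H_{2i+3}=\la E,\ \sigma_{i-1}\tau_i^{-1}\ra .
\]
As $\rho_i$ centralizes this subgroup, we may define
\[
\sigma_i=\rho_i^{\,\tau_i}=\rho_i^{\,\sigma_{i-1}} .
\]
The first expression shows that $\sigma_i$ commutes with $A$ and $h_i$, and the second that it commutes with $h_1,\dots,h_{i-1}$. This proves (a). By \eqref{eq:both} the group $H_{2i+3}$ fixes $o\in\Omega_i$, so (b) follows from Lemma \ref{lem:marked}(2) with $g=\tau_i$.

Now put $\bar w=w(b_1,b_2)$ and $\omega_w=[\sigma_s,\bar w]$. If $w=1$ in $\Pi$, then $\bar w\in L$, and $\omega_w=1$ by (a).

Suppose that $w\neq 1$ in $\Pi$, so that $\bar w\in E\setminus L$. Then $\bar w$ moves $o'\in\Omega_s$, and so the element $g=\tau_s\bar w\tau_s^{-1}$ of $G_{n-1}$ moves $o$. Since $H_n$ fixes $o$, we have $g\notin H_n$. Therefore $[\ell_n,g]=\ell_n^{-1}g^{-1}\ell_n g$ is cyclically reduced of length four in the amalgam \eqref{eq:amalgam} for $k=n$, and it has infinite order. So does its conjugate $[\ell_n,g]^{\tau_s}=\omega_w$.
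\end{proof}

\section{The proof of Theorem B}\label{sec:B}

Fix the tower of Theorem \ref{thm:tower}, and let $\Gamma$ be the group given by Theorem \ref{thm:compress}. We regard $\omega=\omega_w$ as a word in $a,x_1,\dots,x_n$. Since $G_n$ embeds in $\Gamma$, the element $a$ has order $m$ in $\Gamma$, and $\omega$ is trivial or of infinite order according as $w=1$ or $w\neq 1$ in $\Pi$.

Introduce two further letters $y_1,y_2$, put $c=y_1^2y_2^2$, and define
\begin{equation}\label{eq:Gw}
\Gamma_w=\left\la\, a,x_1,\dots,x_n,y_1,y_2 \ \middle|\
\begin{array}{l}
a^m=1,\quad x_k^{g_k}=x_k^2\ (1\leq k\leq n),\quad U=1,\\[2pt]
y_1^{\omega}=y_1^2,\quad y_2^{\omega}=y_2^2,\quad a^{c}=a^{-1}
\end{array}\right\ra .
\end{equation}
There are $n+3$ generators and $n+5$ relators. Theorem B is therefore a consequence of the next result.

\begin{proposition}\label{prop:rabin}
The group $\Gamma_w$ is trivial if and only if $w=1$ in $\Pi$.
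\end{proposition}

\begin{proof}
If $w=1$ in $\Pi$, then $\omega=1$ in $\Gamma$, and hence in $\Gamma_w$. It follows that $y_1=y_2=1$, so $c=1$ and $a^2=1$. Since $m$ is odd, $a=1$. Then every $g_k$ is trivial, and so is every $x_k$.

Suppose now that $w\neq1$ in $\Pi$. Put
\begin{equation}\label{eq:B}
B=\la\, a,t\mid a^m=1,\ a^t=a^{-1}\ra\cong\bZ/m\rtimes\bZ,\qquad \Delta=\Gamma*_{\la a\ra}B .
\end{equation}
No non-trivial power of $\omega$ or of $t$ lies in the finite group $\la a\ra$. By the normal form theorem for amalgams, $\omega$ and $t$ freely generate a free subgroup of $\Delta$.

Next consider
\[
J=\la\, v,y_1,y_2\mid y_1^v=y_1^2,\ y_2^v=y_2^2\,\ra\cong\bigl(\bZ[\tfrac12]*\bZ[\tfrac12]\bigr)\rtimes\la v\ra .
\]
The conjugates of $c$ by the powers of $v$ are the elements $c_\alpha=y_1^\alpha y_2^\alpha$, where $\alpha$ runs over the integral powers of $2$. For $\alpha\neq\beta$ we have
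\[
c_\alpha c_\beta^{-1}=y_1^\alpha y_2^{\alpha-\beta}y_1^{-\beta},\qquad
c_\alpha^{-1}c_\beta=y_2^{-\alpha}y_1^{\beta-\alpha}y_2^{\beta}.
\]
Thus in a non-empty reduced word in the $c_\alpha$, adjacent syllables may combine but never cancel, and the word is non-trivial in the free product. So the $c_\alpha$ are free generators, and it follows that $v$ and $c$ freely generate a free subgroup of $J$.

We can therefore form the free product of $\Delta$ and $J$, amalgamated by $\omega=v$ and $t=c$. It contains $\Delta$, so it is non-trivial. Eliminating $v$ and $t$ from its presentation gives \eqref{eq:Gw}.
\end{proof}

\section{Surgery on a twist-spun knot}\label{sec:surgery}

We use the following standard facts about smoothly embedded circles in a closed, connected, oriented $4$--manifold (see \cite[Chapter 5]{GS}).

\begin{enumerate}
\item[(S1)] Surgery on a framed circle kills its class in the fundamental group and increases the Euler characteristic by $2$. Two homotopic families of disjoint circles are ambient isotopic.
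\item[(S2)] Each circle has two framings up to homotopy. A spin structure extends over the trace of the surgery for exactly one of them, the \emph{spin framing}. If the spin structure is changed by $\xi\in H^1(-;\bZ/2)$, then the spin framing changes exactly when $\xi$ is non-zero on the circle.
\item[(S3)] Surgery on the \emph{core} $S^1\times\{*\}$ of a summand $S^1\times S^3$ removes that summand, for either framing. Surgery on a circle in $S^4$ gives $S^2\times S^2$ for the spin framing, and $S^2\tw S^2$ for the other.
\end{enumerate}

A thickening of the presentation \eqref{eq:B} of $B$ has a boundary of Euler characteristic $2$. The following manifold does better.

\begin{proposition}\label{prop:base}
There is a closed spin $4$--manifold $M_0$ with $\pi_1(M_0)=B$ and $\chi(M_0)=0$, such that surgery on a circle representing $t$, with the spin framing, gives $S^4$.
\end{proposition}

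\begin{proof}
By Zeeman's theorem \cite{Zeeman}, the $2$--twist spin of a classical knot is a smooth $2$--knot in $S^4$ whose exterior fibres over the circle. The fibre is the punctured double branched cover of the knot, and the monodromy is the covering involution. For the $(2,m)$ torus knot the cover is a lens space with fundamental group $\bZ/m$, on which the involution acts by $-1$. So the group of this $2$--knot is $B$, with $t$ a meridian.

Let $M_0$ be obtained from the exterior by gluing in $S^1\times D^3$. Then $\pi_1(M_0)=B$ and $\chi(M_0)=0$. The circle $S^1\times\{0\}$ represents $t$, and surgery on it with a suitable framing gives back $S^4$. The manifold $M_0$ is spin, because it bounds the union of $D^5$ and a $3$--handle. Since $t$ is non-zero in $H_1(M_0;\bZ/2)$, by (S2) we can choose the spin structure so that this framing is the spin framing.
\end{proof}

Let $M_1$ be the connected sum of $M_0$ and $n+2$ copies of $S^1\times S^3$, with cores representing $x_1,\dots,x_n,y_1,y_2$. Then
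\[
\pi_1(M_1)=B*F(x_1,\dots,x_n,y_1,y_2).
\]
Extend the spin structure of $M_0$ to $M_1$. Choose disjoint circles in $M_1$, also disjoint from the cores, as follows:
\[
\begin{array}{ll}
C_k & \text{represents } x_k^{g_k}x_k^{-2}\quad(1\leq k\leq n),\\[2pt]
C_t & \text{represents } tc^{-1},\\[2pt]
C_U & \text{represents } U .
\end{array}
\]
Give $C_1,\dots,C_n$ and $C_t$ their spin framings. Give $C_U$ the spin framing if $X=S^2\times S^2$, and the other framing if $X=S^2\tw S^2$. Let $N$ be the result of surgery on these $n+2$ circles. It does not depend on $w$, and $\chi(N)=0$.

\begin{definition}
Let $M_w$ be obtained from $N$ by surgery, with any framings, on two disjoint circles representing $y_1^{\omega}y_1^{-2}$ and $y_2^{\omega}y_2^{-2}$, where $\omega=\omega_w$.
\end{definition}

\begin{proof}[The proof of Theorem A]
Fix a triangulation of $N$, and edge loops representing the generators of its fundamental group. A triangulation of some $M_w$ can be computed from $w$, exactly as in Markov's construction \cite{Markov,CL,Tancer}. Indeed, one can search through the subdivisions of $N$ for two disjoint PL embeddings of $S^1\times D^3$ whose cores are homotopic to the two given loops. These conditions have finite certificates and can be satisfied, so the search ends. One then replaces each $S^1\times D^3$ by $D^2\times S^2$.

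By (S1) we have $\chi(M_w)=4$. Eliminating $t=c$ from the resulting presentation of the fundamental group gives $\pi_1(M_w)=\Gamma_w$. So statement (2) follows from Proposition \ref{prop:rabin}.

Suppose now that $w=1$ in $\Pi$. The relations of $\Gamma$ hold in $\pi_1(N)$, so $\omega=1$ there. The two circles defining $M_w$ are therefore homotopic in $N$, up to orientation, to the cores representing $y_1$ and $y_2$. By (S1) they are isotopic to these cores. Hence $M_w$ is diffeomorphic to the result of surgery in $M_1$ on the framed circles $C_1,\dots,C_n,C_t,C_U$ and on these two cores, with some framings.

Each of the words defining $C_1,\dots,C_n,C_t,C_U$ has even exponent sum in $y_1$ and in $y_2$. By (S2) we may change the spin structure on the last two summands of $M_1$ so that both cores have the spin framing, without changing the spin framing of any of the other circles.

We now carry out these disjoint surgeries in a different order. In the first three steps below the spin structure is carried along, and so is the property of a framing being spin.
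\begin{enumerate}
\item[(i)] Surgery on the two cores removes the last two summands, and leaves $M_0\#\,n(S^1\times S^3)$.
\item[(ii)] The circle $C_t$ now represents $t$, so it is isotopic to the circle of Proposition \ref{prop:base}. It has the spin framing, so surgery on it gives $S^4\#\,n(S^1\times S^3)$.
\item[(iii)] In this manifold $a=1$, so $C_k$ represents $x_k^{-1}$. The circles $C_1,\dots,C_n$ are isotopic to the cores, and surgery on them gives $S^4$.
\item[(iv)] There remains the circle $C_U$ in $S^4$. By (S3) and the choice of its framing, surgery on it gives $X$.
\end{enumerate}
This proves statement (1). An algorithm for recognizing $X$ up to PL homeomorphism, homeomorphism or homotopy equivalence would thus solve the word problem in $\Pi$.
\end{proof}

\begin{corollary}\label{cor:sum}
Let $Y$ be a closed connected triangulated $4$--manifold. Then $Y\#(S^2\times S^2)$ and $Y\#(S^2\tw S^2)$ are unrecognizable. In particular this holds for $\#_k(S^2\times S^2)$ for all $k\geq1$, and for $\#_i\,\mathbb{CP}^2\,\#_j\,\overline{\mathbb{CP}}{}^2$ for all $i,j\geq 1$.
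\end{corollary}

\begin{proof}
Both choices of $X$ admit orientation-reversing diffeomorphisms, so $Y\#M_w$ is PL homeomorphic to $Y\#X$ if $w=1$ in $\Pi$. Otherwise $\pi_1(Y\#M_w)=\pi_1(Y)*\Gamma_w$ needs more generators than $\pi_1(Y)$, by Grushko's theorem. For the last assertion, recall that $S^2\tw S^2\cong\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$.
\end{proof}

\begin{proof}[The proof of Theorem C]
In $M_0\#\,n(S^1\times S^3)$, do surgery with the spin framings on circles representing the $x_k^{g_k}x_k^{-2}$ and $U$. The result is a spin manifold $N'$ with fundamental group $\Delta=\Gamma*_{\la a\ra}B$. This group contains $G_n$, so its word problem is unsolvable. By steps (ii)--(iv) above, surgery in $N'$ on a spin-framed circle representing $t$ gives $S^2\times S^2$. The belt sphere of this surgery has the same exterior as the circle, and so its complement has fundamental group $\Delta$.
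\end{proof}

\section{Some further remarks and questions}\label{sec:remarks}

\noindent\textbf{\S 6A. The $4$--sphere.} Among the simply connected triangulated $4$--manifolds, those with Euler characteristic less than $4$ are homeomorphic to $S^4$ or $\mathbb{CP}^2$. Our method does not reach either of them. Steps (i)--(iii) in the proof of Theorem A produce the standard $S^4$, and the entire summand $S^2\times S^2$ is due to the one relator $U$.

\begin{question}
Is there a knot $S^2\subset S^4$ whose group contains the tower group $G_n$ of Theorem \ref{thm:tower}? Is there one whose group has unsolvable word problem?
\end{question}

\noindent\textbf{\S 6B. Balanced presentations.} The group $\Gamma$ has only one more relator than generators, is normally generated by $a$, and has unsolvable word problem. The second extra relator in Theorem B is the one which kills $a$ when $w=1$. It involves $\omega_w$, which need not commute with the $a_k$, so the proof of Theorem \ref{thm:compress} does not allow us to absorb it into $U$.

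\begin{question}
Is triviality decidable for presentations with $d$ generators and $d+1$ relators?
\end{question}

The corresponding question for $d$ relators is the classical triviality problem for balanced presentations, and it is likewise not decided by our results.

\medskip
\noindent\textbf{\S 6C. Size.} We have minimized $r-d$ and nothing else. The number of generators in Theorem B grows linearly with the number of relators of $\Pi$, and the exponent $m$ is enormous. For small values of $d$ and $r$ separately, see \cite{KLR}.

\end{document}
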